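# Finite volume corrections to one-step replica symmetry breaking in a magnetic field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the first finite volume correction to the mean free energy of Ising spin glasses with even interactions in a non-zero field. Throughout the strictly stable one-step phase we prove that $\mathbb E\ln Z_N=N\mathcal P-\frac1{2m}\ln N+O(1)$, where $\mathcal P$ is the Parisi value and $m$ is the size of the blocks. Campellone, Parisi and Virasoro predicted this term when different states have zero overlap. Here that overlap is positive, and the correction is much smaller than the sample-to-sample fluctuations. We obtain it by computing the remainder of Guerra's interpolation near its end point.

## 1. Introduction

The Parisi formula gives the free energy of a mean field spin glass in the infinite volume limit [9, 14], but not the rate at which the limit is reached. Campellone, Parisi and Virasoro [3] studied this question for one step of replica symmetry breaking. By summing over saddle points with blocks of all sizes they predicted

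$$\mathbb E\ln Z_N=N\mathcal P-\frac1{2m}\ln N+O(1),\tag{1}$$

together with an expression for the constant. Their derivation rests on two conjectures and assumes that the overlap $q_0$ between different states is zero. They proposed the $p$-spin models as a test.

The logarithm is known in the random energy model [6], whose further corrections are studied in [7]; for that model in a random field see [1]. Subag [12], building on [13], proved its analogue in probability for the pure spherical model at large inverse temperature and zero field. Nam, Sly and Sohn [11] found it in random regular NAE-SAT. For Ising mixed $p$-spin models with broken replica symmetry, the estimates that we know of are powers of $N$. For instance, Aronow and Lopatto [2] place $N\mathcal P-\mathbb E\ln Z_N$ between $cN^{1/12}$ and $CN^{1/3}$ in the low temperature Sherrington–Kirkpatrick model at zero field, which is not a one-step model.

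In this note we prove (1) for Ising spins in a field, where $q_0>0$. This case has a difficulty of its own. The variable $\ln Z_N$ has Gaussian fluctuations of order $\sqrt N$ [5], so the logarithm cannot be read from a limit law or from a tightness statement.

We work instead with Guerra's interpolation at distance $s/N$ from its end point. Its remainder comes mostly from rare events on which two replicas have the wrong one of the two allowed overlaps. These events occur only at the two ends of the range of a certain likelihood ratio. An integration by parts relates their probability to the length of this range. The resulting remainder is $1/(ms)$ for $1\ll s\ll\sqrt N$, and its integral is the term in (1).

We use Talagrand's coupled systems [14, 15], an idea of quadratic coupling due to Guerra and Toninelli [10], and an identity of Ghirlanda–Guerra type [8]. The new ingredients are Lemma 1, which compares many coupled systems simultaneously with the uncoupled one, and Lemma 3, which locates the rare events.

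## 2. A short review of the one-step solution

Let $\xi(r)=\sum_p\beta_p^2r^p$ be a non-zero finite sum over even $p\ge2$. For $\sigma,\tau\in\{-1,1\}^N$ put $R(\sigma,\tau)=\sigma\cdot\tau/N$. Let $H$ be the centred Gaussian field with covariance $N\xi(R)$, and let

$$Z_N=\sum_\sigma\exp\big(H(\sigma)+h\,\mathbf 1\cdot\sigma\big),\qquad h\ne0 .$$

The temperature is absorbed in $\xi$ and $h$. We write

$$\theta(q)=q\xi'(q)-\xi(q),\qquad \Delta(r,q)=\xi(r)-r\xi'(q)+\theta(q).$$

By convexity, $0\le\Delta(r,q)\le C(r-q)^2$ on $[-1,1]^2$.

For a step function $x\ge0$ on $[0,1]$, let $\Phi(q,z)$ solve

$$\partial_q\Phi=-\tfrac12\xi''(q)\big(\Phi''+x(q)\Phi'^2\big),\qquad\Phi(1,z)=\ln2\cosh z,$$

where primes on $\Phi$ refer to $z$. Set $\mathcal P(x)=\Phi(0,h)-\frac12\int x\,d\theta$. The Parisi formula states that $N^{-1}\mathbb E\ln Z_N$ tends to the infimum $\mathcal P$ of $\mathcal P(x)$ over non-decreasing $x\le1$.

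A one-step order parameter is $x=m1_{[q_0,q_1)}+1_{[q_1,1]}$, with $0<q_0<q_1<1$ and $0<m<1$. Let $h_q$ solve $dh_q=\xi''x\,\Phi'(q,h_q)\,dq+\sqrt{\xi''}\,dW_q$ with $h_0=h$, and put

$$\Gamma(q)=\mathbb E\,\Phi'(q,h_q)^2,\qquad G(q)=\int_{q_0}^q\xi''(r)\big(\Gamma(r)-r\big)\,dr .$$

We use the standard facts that $0<\Phi''\le1-\Phi'^2$, that $\Gamma'=\xi''\,\mathbb E\,\Phi''^2$, and that the first variation of $\mathcal P(x)$ is $\frac12\int\delta x\,dG$ (see [4]). We call the model *strictly one-step* if, for some such $x$,

$$\Gamma(q_i)=q_i,\quad\Gamma'(q_i)<1\quad(i=0,1),\qquad G(q_1)=0,\qquad G<0\ \text{ on }(q_0,1]\setminus\{q_1\}.\tag{2}$$

On $[0,q_0]$ the process $\Phi''(q,h_q)$ is a martingale, so $\Gamma'<1$ and $G\le0$ there too. Hence $x$ is the minimizer, by [4, Theorem 2]. Conversely, every one-step minimizer satisfies (2) with weak inequalities. Only marginal cases are therefore excluded.

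**Theorem.** *If the model is strictly one-step, there is $C=C(\xi,h)$ such that for all $N$*

$$\Big|\,\mathbb E\ln Z_N-N\mathcal P+\frac1{2m}\ln N\Big|\le C .$$

At the end of Section 6 we verify (2) for the $p$-spin model with large even $p$, in any non-zero field.

From now on $N$ is large, and $c,C$ are positive constants independent of $N$ and of the interpolation parameters. A quantity is *negligible* if it is $O(N^{-k})$ for every $k$, uniformly in these parameters.

## 3. An exact representation

We first recall the calculus of nested Gaussian averages [15, Chapter 14]. Let $S$ be a set of $n$-tuples $\boldsymbol\sigma=(\sigma^1,\dots,\sigma^n)$, and let $\mathcal H$ be a function on $S$. For $r=1,\dots,k$ let $(z_r^a)_{a\le n}$ be centred Gaussian vectors in $\mathbb R^N$. They are independent for different levels $r$ and different sites, and have covariance $C_r^{ab}$ at each site. Given exponents $0=y_0<y_1\le\dots\le y_k\le y_{k+1}=1$, put

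$$Y_k=\ln\sum_{\boldsymbol\sigma\in S}\exp\Big(\mathcal H(\boldsymbol\sigma)+\sum_{r,a}z_r^a\cdot\sigma^a\Big),\qquad Y_{r-1}=\frac1{y_r}\ln\mathbb E_{z_r}e^{y_rY_r}.$$

The *tilted law* $\langle\cdot\rangle$ gives the fields the density $\prod_re^{y_r(Y_r-Y_{r-1})}$, and then draws $\boldsymbol\sigma$ from the Gibbs measure. We write $\langle\cdot\rangle_l$ for two samples $\boldsymbol\sigma,\boldsymbol\tau$ that share the first $l$ fields and are conditionally independent given them.

When $\mathcal H$ varies in directions $U,U'$, the first derivative of $Y_0$ is $\langle U\rangle$. The second derivative is

$$\langle U(\boldsymbol\sigma)U'(\boldsymbol\sigma)\rangle-\sum_{l\ge0}(y_{l+1}-y_l)\langle U(\boldsymbol\sigma)U'(\boldsymbol\tau)\rangle_l .\tag{3}$$

When the covariances vary, the heat equation then gives

$$dY_0=\frac N2\sum_{r,a,b}dC_r^{ab}\Big[\langle R(\sigma^a,\sigma^b)\rangle-\sum_{l\ge r}(y_{l+1}-y_l)\langle R(\sigma^a,\tau^b)\rangle_l\Big].\tag{4}$$

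Now let $0\le t\le1$, and put $s=N(1-t)$ and $V=\xi'(q_1)-\xi'(q_0)$. Let $z_0$ and $\zeta$ have independent centred Gaussian entries, of variances $\xi'(q_0)$ and $(1-t)V$. Define

$$H_t(\sigma)=\sqrt t\,H(\sigma)+(h\mathbf 1+\sqrt{1-t}\,z_0)\cdot\sigma,\qquad Z(\zeta)=\sum_\sigma e^{H_t(\sigma)+\zeta\cdot\sigma},$$

$$\phi(y)=\frac1y\ln\mathbb E_\zeta Z(\zeta)^y,\qquad\ell=m\big(\ln Z(\zeta)-\phi(m)\big).$$

Given $\omega=(H,z_0)$, draw two independent fields $\zeta,\zeta'$ with density $e^\ell$, and write $\ell'$ for the value of $\ell$ at $\zeta'$. Draw $\sigma^1,\sigma^2$ from the Gibbs measure with field $\zeta$, and $\sigma^3$ from the one with field $\zeta'$. We denote this conditional law by $\langle\cdot\rangle$ and put $\nu=\nu_t=\mathbb E\langle\cdot\rangle$. Set

$$R_1=R(\sigma^1,\sigma^2),\qquad R_0=R(\sigma^1,\sigma^3).$$

Guerra's sum rule [9] reads

$$N\mathcal P-\mathbb E\ln Z_N=\int_0^N\mathbb ED\,ds,\qquad D=\tfrac12\big\langle(1-m)\Delta(R_1,q_1)+m\Delta(R_0,q_0)\big\rangle .\tag{5}$$

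We need one more identity. Put

$$e_*=\xi(1)-(1-m)\xi(q_1)-m\xi(q_0),\qquad\mathcal E=\sqrt t\,H(\sigma^1)/N-te_* .$$

Integrate by parts in $H(\sigma^1)$. Up to a factor $N\sqrt t$, differentiating the logarithm of the Gibbs weight produces $\xi(1)-\xi(R_1)$, and differentiating $\ell$ produces $m(\xi(R_1)-\xi(R_0))$. So for smooth $f$, bounded with bounded derivative,

$$\begin{aligned}\frac{\nu[\mathcal Ef(\ell)]}{t}={}&\nu\Big[f(\ell)\Big((1-m)\big(\xi(q_1)-\xi(R_1)\big)-m\big(\xi(R_0)-\xi(q_0)\big)\Big)\Big]\\&+m\,\nu\big[f'(\ell)\big(\xi(R_1)-\xi(R_0)\big)\big].\end{aligned}\tag{6}$$

Directly from the definitions we also have

$$\langle e^{\lambda\ell/m}\rangle=\exp\big[(m+\lambda)\big(\phi(m+\lambda)-\phi(m)\big)\big].\tag{7}$$

Besides the Parisi formula, we use two published estimates. Both hold for every $\epsilon>0$.

**(A)** For $t_0<1$ we have $\nu_t(|R_i-q_i|>\epsilon)\le Ce^{-cN}$ for $i=0,1$, uniformly in $t\le t_0$. This is the combination of Theorems 2.2 and 2.4 and Proposition 2.5 of [14], applied to the exact minimizer. The measures called $\mu_1,\mu_2$ there give the laws of our $R_0,R_1$.

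**(B)** At $t=1$ we have $\nu(R_1\le q_0-\epsilon)\le Ce^{-cN}$. This is the positivity of the overlap, [15, Section 14.12] and [4, Theorem 7].

## 4. New estimates

Fix $\epsilon_0>0$ smaller than $\frac14\min(q_0,\,q_1-q_0,\,1-q_1)$, such that $\Gamma'\le1-c$ within distance $2\epsilon_0$ of $q_0$ and of $q_1$. Put $\bar\ell=\frac12m^2s\,(\theta(q_1)-\theta(q_0))$. We measure small fluctuations by

$$\Lambda=N\Big[\sum_{i=0,1}(R_i-q_i)^21_{\{|R_i-q_i|\le\epsilon_0\}}+\mathcal E^2\wedge1+\Big(\frac{\ell-\bar\ell}N\Big)^2\wedge1\Big],$$

and large ones by

$$\mathcal B=\bigcup_{i=0,1}\{|R_i-q_i|>\epsilon_0\},\qquad J(s)=N\int_0^{1-s/N}\nu_t(\mathcal B)\,dt .$$

Thus $J'(s)=-\nu(\mathcal B)$, and

$$D\le C\big(\langle\Lambda\rangle/N+\langle1_{\mathcal B}\rangle\big).\tag{8}$$

The first estimate says that the large fluctuations control the small ones, including their tails.

**Lemma 1.** *For $0\le s\le N$ and $\kappa\ge0$,*
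$$\nu[(\Lambda-\kappa)_+]\le C\big(e^{-c\kappa}+J(s)\big).$$

*Proof.* Fix the time $T=1-s/N$ at which the bound is wanted, and let $0\le t\le T$.

*Step 1: auxiliary systems.* Consider the circle $w_\varphi=\sqrt{q_0}(\cos\varphi,\sin\varphi)$. Let $B(w)$ and the $N$ coordinates of $z(w)$ be independent centred Gaussian processes on it, with covariances $\theta(w\cdot w')$ and $\xi'(w\cdot w')$ respectively. All our systems share the *root variables* $H,z_0,z(\cdot),B(\cdot)$.

A system is specified by the following data: $n\le2$ copies, a set $S$, an amplitude $\rho>0$, points $w^a$ of the circle, a matrix path $Q(q)$ on $[q_0,1]$ starting from $(w^a\cdot w^b)$, and a non-decreasing step exponent $y(q)$. In the nested average of Section 3 take

$$\mathcal H=\sum_a\Big[\rho\sqrt t\,\big(H(\sigma^a)+\sqrt NB(w^a)\big)+\sigma^a\cdot\big(h\mathbf 1+\sqrt{1-T}\,z_0+\rho\sqrt{T-t}\,z(w^a)\big)\Big].$$

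The levels are the intervals on which $y$ is constant. Let $Q_0,\dots,Q_k$ be the values of $Q$ at their end points. Level $r$ has covariance $\rho^2(T-t)(\xi'(Q_r)-\xi'(Q_{r-1}))$, where $\xi'$ acts entrywise.

To these levels we add two fields that do not depend on $t$. The first, called *frozen*, has variance $(1-T)V$ and is placed as specified below. The second has variance $(1-T)(\xi'(1)-\xi'(q_1))$, has exponent $1$, and is independent between copies. Put

$$F(t)=\frac{Y_0}n-\frac{N\rho^2(T-t)}{2n}\sum_{a,b}\int y\,d\theta(Q^{ab})-\frac{N(1-T)}2\int x\,d\theta .$$

The *reference system* $F_0$ has $n=\rho=1$, no constraint, the point $w_0$, $Q(q)=q$, $y=x$, and frozen exponent $m$. At time $t$ it reproduces the law $\nu_t$, and $\mathbb EF_0(0)=N\mathcal P$.

Each of the other systems carries an integer $j$ and an event $E$. Below, $\lambda_0$ is a small constant.

* *Pairs.* For $i\in\{0,1\}$ and $|j|\le\epsilon_0\sqrt N+1$, let $u=q_i+j/\sqrt N$. Take $n=2$, $\rho=1$ and $S=\{|R(\sigma^1,\sigma^2)-u|\le N^{-1/2}\}$. Take $Q^{11}=Q^{22}=q$ and $Q^{12}=q\wedge u$, with $y=x/2$ below $u$ and $y=x$ above $u$. The points are $w_0,w_0$ if $u\ge q_0$, and $w_{\pm\varphi}$ with $q_0\cos2\varphi=u$ if $u<q_0$. For $i=1$ the frozen field is common to the copies and has exponent $m/2$. For $i=0$ the copies have independent frozen fields with exponent $m$. The event is $\{|R_i-u|\le N^{-1/2}\}$.

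* *Energy.* For $1\le|j|\le\sqrt N$, let $\lambda=\lambda_0j/\sqrt N$. Take the reference system with $\rho=1+\lambda$, and subtract $\lambda NTe_*+\lambda_0j^2$ from $F$. The event is $\{\mathcal E/j\ge N^{-1/2}\}$.

* *Likelihood.* For the same $j$ and $\lambda$, take the reference system with $m$ replaced everywhere by $m+\lambda$, and subtract $\lambda_0j^2/2$ from $F$. The event is $\{(\ell-\bar\ell)/j\ge\sqrt N\}$.

*Step 2: the systems at time $T$.* We claim that, with $B$ set to zero and $0<\gamma\le m/2$,

$$\langle1_E\rangle\le\exp\gamma\big(F(T)-F_0(T)\big).\tag{9}$$

Since $\langle1_E\rangle\le1$, it suffices to prove this with some number $\ge m/2$ in place of $\gamma$. For a set $S$ of pairs write

$$Z_S(\zeta,\zeta')=\sum_{(\sigma,\tau)\in S}e^{H_t(\sigma)+H_t(\tau)+\zeta\cdot\sigma+\zeta'\cdot\tau}.$$

A probability is at most any power $\le1$ of itself. For pairs with $i=1$ this gives
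$$\langle1_E\rangle\le e^{-m\phi(m)}\,\mathbb E_\zeta Z_S(\zeta,\zeta)^{m/2}=e^{m(F-F_0)}.$$
For $i=0$ it gives
$$\langle1_E\rangle\le e^{-2m\phi(m)}\,\mathbb E_{\zeta,\zeta'}Z_S(\zeta,\zeta')^m=e^{2m(F-F_0)}.$$

For the energy, apply Markov's inequality to $e^{\lambda N\mathcal E}$ at fixed $\zeta$ and take the $m$-th power. The result is $e^{m(F-F_0)}$.

For the likelihood, Markov's inequality and (7) give

$$\ln\langle1_E\rangle\le(m+\lambda)\big(F-F_0+\lambda_0j^2/2\big)+\lambda^2\bar\ell/m^2-\lambda_0j^2/m .$$

Since $\bar\ell\le CN$, this is at most $(m+\lambda)(F-F_0)$ for small $\lambda_0$.

*Step 3: the systems at time $0$.* We claim that for some $c_0>0$ and some $\gamma\in(0,m/2]$,

$$\mathbb E\exp\gamma\big(F(0)-F_0(0)\big)\le Ce^{-2\gamma c_0j^2}.\tag{10}$$

We bound $F(0)-F_0(0)$ by a sum of $N$ independent site terms. The sum will have mean at most $C-cj^2$, and each centred term will have subexponential norm at most $C|j|/\sqrt N$. The logarithm of the left side of (10) is then at most $C-c\gamma j^2+C\gamma^2j^2$, which proves the claim.

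*Likelihood.* The site terms change by $O(|\lambda|)$. Their total mean changes by $O(N\lambda^2)$, because $G(q_1)=0$. The subtracted term $\lambda_0j^2/2$ dominates for small $\lambda_0$.

*Energy.* The site terms change by $O(|\lambda|(1+|z(w_0)|))$, with $z(w_0)$ evaluated at the site. Their mean is the Parisi functional at $x$ with $\xi$ multiplied by $1+T(\rho^2-1)$. By (4) and $\Gamma(q_i)=q_i$, the derivative of the functional with respect to this multiplier is $e_*/2$. So the total mean changes by $\lambda NTe_*+O(N\lambda^2)$, and the subtracted term again dominates.

*Pairs.* For any real $\lambda$, bound $1_S$ by $\exp(\lambda N(R-u)+|\lambda|\sqrt N)$. The nested average then factorizes into site terms $\Psi(\lambda)$, and $\Psi''\le1$ by (3). At $\lambda=0$, a common field with exponent $x/2$ and two independent fields with exponent $x$ both act as two copies of the Parisi recursion. Hence

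$$\Psi(0)=\Phi\big(q_0,g(\varphi)\big)+\Phi\big(q_0,g(-\varphi)\big),\qquad g(\varphi)=h+\sqrt{1-T}\,z_0+\sqrt T\,z(w_\varphi),$$

where $\varphi=0$ if $u\ge q_0$. The $\theta$ terms in $F$ equal those in $F_0$.

The difference $\Psi(0)-2\Phi(q_0,g(0))$ has mean zero. It is a second difference in $\varphi$, so it is bounded by $\varphi^2\sup(|g''|+|g'|^2)$. Since $g$ is a Gaussian trigonometric polynomial, its subexponential norm is at most $C\varphi^2\le C|j|/\sqrt N$.

Next, $\Psi'(0)\in[-1,1]$ is the mean product of the two spins. Their fields follow a single Parisi diffusion up to the time $u'$ defined by
$$\xi'(u')=(1-T)\xi'(q_i)+T\xi'(u),$$
and evolve independently afterwards. So $\mathbb E\Psi'(0)=\Gamma(u')$. The point $u'$ lies between $q_i$ and $u$, and $0\le\Gamma'\le1-c$ there. Therefore $\lambda=u-\Gamma(u')$ satisfies $c|j|\le\sqrt N|\lambda|\le|j|$. With this choice, twice the mean of the bound is at most $-N\lambda^2/2+|\lambda|\sqrt N\le C-cj^2$, as required.

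*Step 4: simultaneous interpolation.* Index the systems by $\alpha$. For a smooth function $\mathcal F$ of the $F_\alpha$, Gaussian integration by parts in the root variables, together with (3) and (4), gives

$$\frac d{dt}\mathbb E\mathcal F=\sum_\alpha\mathbb E[\partial_\alpha\mathcal F\,\mathcal D_\alpha]+\frac N2\sum_{\alpha,\alpha'}\mathbb E[\partial_{\alpha\alpha'}\mathcal F\,\Delta_{\alpha\alpha'}].\tag{11}$$

Here

$$\Delta_{\alpha\alpha'}=\frac{\rho\rho'}{nn'}\sum_{a,b}\big\langle\Delta\big(R(\sigma^a,\tau^b),w^a\cdot w'^b\big)\big\rangle\ge0,$$

where $\boldsymbol\sigma,\boldsymbol\tau$ are drawn independently from the two systems given the root variables, and

$$\mathcal D_\alpha=\frac{N\rho^2}{2n}\sum_{a,b}\Big[\big\langle\Delta(R(\sigma^a,\sigma^b),Q_k^{ab})\big\rangle-\sum_{l\ge0}(y_{l+1}-y_l)\big\langle\Delta(R(\sigma^a,\tau^b),Q_l^{ab})\big\rangle_l\Big].$$

The first term in the bracket is $O(1/N)$, by the constraint $S$. Keeping only $l=0$ in the second, we obtain

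$$\mathcal D_\alpha\le C-\tfrac14Nm\,\Delta_{\alpha\alpha},\qquad\mathcal D_0=-ND,\qquad m\Delta_{00}\le2D .\tag{12}$$

Let

$$X(t)=\ln\sum_{\alpha\ne0}\exp\gamma\big(F_\alpha(t)-F_0(t)+c_0j_\alpha^2\big),$$

and let $\pi_\alpha$ be the normalized terms of this sum. By (10), $\mathbb Ee^{X(0)}\le C$.

Apply (11) to $\psi=\ln(1+e^{X-\kappa(t)})$, where $\kappa(t)$ is chosen below. Its derivatives in $X$ satisfy $0\le\psi''\le\psi'\le1$. For $\alpha,\alpha'\ne0$,

$$\partial_\alpha\psi=\gamma\psi'\pi_\alpha,\qquad\partial_{\alpha\alpha'}\psi\le\gamma^2\psi'\pi_\alpha\delta_{\alpha\alpha'},\qquad\partial_{0\alpha}\psi\le0 .$$

Also $\partial_0\psi=-\gamma\psi'$ and $\partial_{00}\psi=\gamma^2\psi''$. Since $\gamma\le m/2$, the terms $\Delta_{\alpha\alpha}$ are absorbed by (12). Using (8), we are left with

$$\frac d{dt}\mathbb E\psi\le\mathbb E\big[\psi'\big(C+C\langle\Lambda\rangle-\dot\kappa\big)\big]+CN\nu_t(\mathcal B).\tag{13}$$

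At $t=T$, the process $B$ enters each $F_\alpha$ as an additive centred term, independent of the other variables. The function $\psi$ is convex in the $F_\alpha$. So setting $B=0$ can only decrease $\mathbb E\psi$.

Each of the four terms of $\Lambda$ is either at most $1$, or at most $(|j_\alpha|+1)^2$ for some $\alpha$ whose event occurs. Hence (9) gives $\langle e^{c_1\Lambda}\rangle\le C(1+e^{X(T)})$ for a small $c_1>0$. By Jensen's inequality, for a large constant $K_1$ and all $\kappa\ge1$,

$$c_1\langle(\Lambda-K_1\kappa)_+\rangle\le\ln\big(1+e^{-c_1K_1\kappa}\langle e^{c_1\Lambda}\rangle\big)\le e^{-\kappa}+\ln\big(1+e^{X(T)-\kappa}\big).\tag{14}$$

Take $\kappa(t)=\kappa_0e^{K_2t}$ with $\kappa_0\ge1$, and put $U(t)=\nu_t[(\Lambda-K_1\kappa(t))_+]$. For large $K_2$, the right side of (13) is at most $CU(t)+CN\nu_t(\mathcal B)$. Integrating and using (14),

$$U(T)\le Ce^{-\kappa_0}+CJ(s)+C\int_0^TU(t)\,dt .$$

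The function $U$ does not depend on the choice of $T$, and $J$ increases with $T$. Gronwall's inequality gives $U(T)\le C(e^{-\kappa_0}+J(s))$. This proves the lemma for large $\kappa$, and bounded $\kappa$ follows by enlarging $C$. ∎

The second estimate excludes overlaps far from both $q_0$ and $q_1$. Let $\mu$ be the Gibbs measure of $H_t$, without the field $\zeta$. Call $\omega$ *$(\epsilon,M)$-regular* if

$$\mu^{\otimes2}\big(\operatorname{dist}(R,\{q_0,q_1\})>\epsilon\big)\le e^{-M}.$$

**Lemma 2.** *The following hold outside an event of negligible probability.*

*(i) For each $\epsilon>0$ there are $\eta,c>0$ such that $\omega$ is $(\epsilon,cN)$-regular if $s\le\eta N$.*

*(ii) If $N\mathcal P-\mathbb E\ln Z_N\le C\sqrt N$, then $\omega$ is $(N^{-1/10},cN^{4/5})$-regular if $s\le\sqrt N$.*

*Proof.* Outside an event of probability $e^{-cN}$ we have $\max_\sigma|H_t-H_1|\le C\sqrt{sN}$. So it suffices to treat $t=1$.

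For (i), overlaps below $q_0-\epsilon$ are covered by (B). Let $u\ge q_0+\epsilon$ be a possible overlap with $|u-q_1|\ge\epsilon$. Use the pair system with $T=1$ and $S=\{R=u\}$, but with exponent $(x+\lambda)/2$ below $u$. The exponent is still non-decreasing if $0<\lambda\le m$. Apply (11) with $\mathcal F=F$, and drop the constraint at time $0$. This gives

$$\mathbb E\ln Z_S\le2N\mathcal P\big(x+\lambda1_{[q_0,u)}\big)=2N\mathcal P+N\lambda G(u)+O(N\lambda^2).$$

By (2), this is at most $2N\mathcal P-cN$ for a small fixed $\lambda$, uniformly in $u$. The Parisi formula, Gaussian concentration and a union bound prove (i).

For (ii), part (i) leaves only the overlaps within $\epsilon_0$ of $q_0$ or $q_1$. For the pair systems with $T=1$, equations (10)–(12) give
$$\mathbb E\ln Z_S\le2N\mathcal P+C-cj^2.$$
If $|j|\ge N^{2/5}-1$, this is at most $2\,\mathbb E\ln Z_N-cN^{4/5}$. Deviations of order $N^{4/5}$ have probability at most $e^{-cN^{3/5}}$, and a union bound concludes. ∎

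The remaining large fluctuations are the two mismatches

$$A_0=\{|R_1-q_0|\le\epsilon\},\qquad A_1=\{|R_0-q_1|\le\epsilon\}.$$

Put $v=Vs$ and $\ell_i=\frac12m^2vq_i$. Since $d\theta=q\,d\xi'$, we have $\ell_0<\bar\ell<\ell_1$, and all three numbers are proportional to $s$. The third estimate says that $\ell$ stays in $[\ell_0,\ell_1]$, and that a mismatch forces it to the corresponding end.

**Lemma 3.** *There is $K$ with the following property. Let $\omega$ be $(\epsilon,M)$-regular, with $M\ge K\sqrt{sN}$, $e^{-M/8}\le\epsilon$ and $K\epsilon\le\delta^2\le1$. Then the events*

$$\{\ell\notin[\ell_0-\delta s,\ell_1+\delta s]\},\qquad A_i\cap\{|\ell-\ell_i|>\delta s\}\quad(i=0,1)$$

*have $\langle\cdot\rangle$-probability at most $Ce^{-c\delta^2s}$. Moreover, each of $R_0,R_1$ is within $\epsilon$ of $\{q_0,q_1\}$ except with $\langle\cdot\rangle$-probability $e^{-M/8}$.*

*Proof.* Here $\omega$ is fixed, and expectations refer to the fields only. Let $S_i=\{|R-q_i|\le\epsilon\}$.

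All the tilted laws below involve fields of variance at most $v/N$ per site. Take as base measure the Gaussian law times copies of $\mu$, or of $\mu^{\otimes2}(\cdot\,|S_i)$. The tilted density is at most $\exp(C\sqrt N\sum|z_r^a|+C\sqrt{sN})$, and this bound has Gaussian mean at most $e^{C\sqrt{sN}}$. So, for large $K$, tilting multiplies the probability of any event concerning the spins by at most $e^{M/8}$. This proves the last assertion.

If $\mu^{\otimes2}(S_i)\le e^{-M/4}$, the same bound gives $\langle1_{A_i}\rangle\le e^{-M/8}$, which suffices. Otherwise, conditioning two samples on $S_i$ costs a factor at most $e^{M/2}$. We may therefore assume that every mean overlap between different samples in (4) satisfies

$$q_0-3\epsilon\le\langle R(\sigma^a,\tau^b)\rangle_l\le q_1+3\epsilon .\tag{15}$$

Let $0<\lambda\le\frac12\min(m,1-m)$.

*The range of $\ell$.* For $m/2\le y<y'\le1$, move the variance of $\zeta$ from a level with exponent $y$ to a level with exponent $y'$. By (4) and (15),

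$$\tfrac12v(q_0-3\epsilon)\le\frac{\phi(y')-\phi(y)}{y'-y}\le\tfrac12v(q_1+3\epsilon).\tag{16}$$

With (7), this gives

$$\langle e^{\lambda(\ell-\ell_1)/m}\rangle\le e^{C(\lambda^2+\epsilon)s},\qquad\langle e^{-\lambda(\ell-\ell_0)/m}\rangle\le e^{C(\lambda^2+\epsilon)s}.\tag{17}$$

*The lower end.* Let $y=(m+\lambda)/2$. Consider $y^{-1}\ln\mathbb EZ_{S_0}(\zeta,\zeta')^y$, where the two fields have correlation $\vartheta\in[0,1]$. At $\vartheta=0$ it is at most $2\phi(y)$. By (4), its derivative in $\vartheta$ is

$$v\big[\langle R(\sigma^1,\sigma^2)\rangle-(1-y)\langle R(\sigma^1,\tau^2)\rangle_1\big]\le v(yq_0+C\epsilon).$$

By (16), its value at $\vartheta=1$ is therefore at most $2\phi(m)+v(\lambda q_0+C\epsilon)$. As in Step 2 of Lemma 1,

$$\langle1_{A_0}e^{\lambda\ell/m}\rangle\le e^{-2y\phi(m)}\,\mathbb EZ_{S_0}(\zeta,\zeta)^y\le e^{yv\lambda q_0+C\epsilon s}.$$

Hence

$$\langle1_{A_0}e^{\lambda(\ell-\ell_0)/m}\rangle\le e^{C(\lambda^2+\epsilon)s}.\tag{18}$$

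*The upper end.* Now let $y=m-\lambda$, and use two levels on $S_1$. The first has exponent $m/2$ and a common field of variance $(1-\vartheta)v/N$. The second has exponent $y$ and independent fields of variance $\vartheta v/N$. At $\vartheta=0$ we have $Y_0\le2\phi(m)$. By (4) and (15),

$$\begin{aligned}\partial_\vartheta Y_0&=\frac v2\Big[-2\langle R(\sigma^1,\sigma^2)\rangle+(1-y)\sum_{a\ne b}\langle R(\sigma^a,\tau^b)\rangle_2+\Big(y-\frac m2\Big)\sum_{a,b}\langle R(\sigma^a,\tau^b)\rangle_1\Big]\\&\le v(-\lambda q_1+C\epsilon).\end{aligned}$$

Consequently, with independent fields $\zeta,\zeta'$,

$$\langle1_{A_1}e^{-\lambda(\ell+\ell')/m}\rangle\le e^{-2y\phi(m)}\,\mathbb EZ_{S_1}(\zeta,\zeta')^y\le e^{-yv\lambda q_1+C\epsilon s}.$$

Hence

$$\langle1_{A_1}e^{-\lambda(\ell+\ell'-2\ell_1)/m}\rangle\le e^{C(\lambda^2+\epsilon)s}.\tag{19}$$

Take $\lambda=c\delta$ and apply Markov's inequality to (17)–(19). On $A_1$, combine (19) with the upper bound on $\ell'$ given by (17). ∎

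## 5. The bounded part

We now insert these estimates in (6). Write

$$\chi=\xi(q_1)-\xi(q_0),\qquad p_0=(1-m)\nu(A_0),\qquad p_1=m\,\nu(A_1).$$

Suppose that $t\ge1/2$, that $\epsilon\le\epsilon_0$, and that we are in one of the two cases of Lemma 2, with $M\ge K\sqrt{sN}$. Outside a negligible event, $\mathcal B=A_0\cup A_1$ and

$$\xi(q_1)-\xi(R_1)=(\chi+O(\epsilon))1_{A_0}+O\big(\sqrt{\Lambda/N}\big),$$

$$\xi(R_0)-\xi(q_0)=(\chi+O(\epsilon))1_{A_1}+O\big(\sqrt{\Lambda/N}\big).$$

Also $|\mathcal E|\le C\sqrt{\Lambda/N}$, because $\max|H|\le CN$ apart from a Gaussian tail. So for $|f|\le2$ and $|f'|\le C$, up to a negligible error,

$$\begin{aligned}&\chi\,\nu\big[f(\ell)\big((1-m)1_{A_0}-m1_{A_1}\big)\big]+m\,\nu\big[f'(\ell)\big(\xi(R_1)-\xi(R_0)\big)\big]\\&\qquad=O\Big(\nu\big[|f(\ell)|\sqrt{\Lambda/N}\big]+\epsilon(p_0+p_1)\Big).\end{aligned}\tag{20}$$

In this section we treat $s\ge\sqrt N$. Fix $\delta>0$ with $\ell_0+3\delta s\le\bar\ell\le\ell_1-3\delta s$. Then fix $\epsilon$ small, and then $\eta$ small, so that Lemmas 2(i) and 3 apply for $\sqrt N\le s\le\eta N$.

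Choose $f$ equal to $1$ below $\bar\ell-2\delta s$, to $0$ within $\delta s$ of $\bar\ell$, and to $-1$ above $\bar\ell+2\delta s$, with $|f|\le1$ and $|f'|\le C/s$. By Lemma 3, the first term of (20) is $\chi(p_0+p_1)$ up to a negligible error. For small $\epsilon$ it absorbs the term $\epsilon(p_0+p_1)$.

Wherever $f$ or $f'$ is non-zero, we have $\Lambda\ge\kappa:=\delta^2s^2/N\ge\delta^2$. On that event, both $\sqrt{\Lambda/N}$ and $|f'|$ are at most $C\Lambda/s$, and $\Lambda\le2(\Lambda-\kappa/2)_+$. Lemma 1 therefore gives

$$-J'(s)=\nu(\mathcal B)\le\frac Cs\Big(e^{-cs^2/N}+J(s)\Big)+\text{negligible}.$$

By (A), $J(\eta N)$ is negligible. Multiply by $s^C$ and integrate from $\sqrt N$ to $\eta N$. We find

$$J(\sqrt N)\le C\int_1^\infty r^{C-1}e^{-cr^2}\,dr+\text{negligible}=O(1).\tag{21}$$

By (8) and Lemma 1 with $\kappa=0$, it follows that

$$0\le\int_{\sqrt N}^N\mathbb ED\,ds\le C .\tag{22}$$

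Since $D$ is bounded, (5) now gives $N\mathcal P-\mathbb E\ln Z_N\le C\sqrt N$. This is the hypothesis of Lemma 2(ii).

## 6. Finite $N$ corrections

Let $s_0\le s\le\sqrt N$, where $s_0$ is a large constant. Take $\epsilon=N^{-1/10}$ and $\delta=s^{-1/20}$. Then $\epsilon\le\delta^4$ and $\sqrt{sN}\le N^{3/4}$, so Lemmas 2(ii) and 3 apply. Put

$$L=\ell_1-\ell_0=\tfrac12m^2V(q_1-q_0)\,s,\qquad\eta_s=\sqrt{\nu(\Lambda)/N}\le C\,\frac{1+J(s)}{\sqrt N}.$$

The last inequality comes from Lemma 1. Negligible terms and $e^{-c\delta^2s}$ are $O(s^{-2})$ in this range.

With $f=1$, equation (20) gives

$$p_0-p_1=O\big(\eta_s+\delta(p_0+p_1)+s^{-2}\big).$$

Next choose $f(\ell)=(\ell-\ell_0)/L$ on $[\ell_0-\delta s,\ell_1+\delta s]$, extended smoothly with $|f|\le2$ and $|f'|\le1/L$. By Lemma 3, outside an event of probability $O(s^{-2})$ we have $f'=1/L$, together with $f=O(\delta)$ on $A_0$ and $f=1+O(\delta)$ on $A_1$. Moreover,
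$$\nu[\xi(R_1)-\xi(R_0)]=\chi+O(p_0+p_1+\eta_s+s^{-2}).$$
Since $1/L\le C\delta$, equation (20) becomes

$$\frac mL-p_1=O\big(\eta_s+\delta(p_0+p_1)+s^{-2}\big).$$

For large $s_0$, the terms $\delta(p_0+p_1)$ can be absorbed. The two relations give

$$p_i=\frac mL+O\big(\eta_s+s^{-21/20}\big),\qquad i=0,1.\tag{23}$$

In particular $-J'(s)\le C/s+C(1+J(s))/\sqrt N$. Gronwall's inequality and (21) give $1+J(s)\le C(1+\ln(\sqrt N/s))$. Hence

$$\int_{s_0}^{\sqrt N}\eta_s\,ds\le C .\tag{24}$$

We can now evaluate the remainder in (5):

$$\mathbb ED=\tfrac12\big[p_0\Delta(q_0,q_1)+p_1\Delta(q_1,q_0)\big]+O\big(\epsilon(p_0+p_1)+\eta_s^2+s^{-2}\big).$$

The two values of $\Delta$ add up to $V(q_1-q_0)$, and this factor cancels against the same factor in $L$. Since $\eta_s$ is bounded, (23) yields

$$\mathbb ED=\frac1{ms}+O\big(\eta_s+s^{-21/20}\big).\tag{25}$$

The range $s\le s_0$ contributes $O(1)$ to (5). Combining (22), (24) and (25),

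$$N\mathcal P-\mathbb E\ln Z_N=\int_{s_0}^{\sqrt N}\frac{ds}{ms}+O(1)=\frac1{2m}\ln N+O(1).$$

This proves the Theorem. ∎

It remains to exhibit models that satisfy (2). At zero field, the one-step phase of the pure Ising model was established by Zhou [16]. In a field we give a direct argument for large $p$. Write $\mathcal S(z)=\ln2\cosh z-z\tanh z$.

**Proposition.** *Let $h\ne0$ and $\beta^2>2\mathcal S(h)$. For all large even $p$, the model $\xi(r)=\beta^2r^p$ is strictly one-step. As $p\to\infty$, $m$ tends to the root $m_*\in(0,1)$ of $\beta^2m^2=2\mathcal S(mh)$.*

The condition on $\beta$ describes the whole frozen phase of the random energy model in the field $h$.

*Proof.* Fix $0<m_-<m_*<m_+<1$ and $\bar q\in(\tanh^2h,1)$. Consider the box

$$q_0\in[0,\bar q],\qquad q_1\in[1-p^{-2},1],\qquad m\in[m_-,m_+].$$

Uniformly on the box, $\xi'(q_0)\to0$, $\xi''(q_0)\to0$ and $V\sim\beta^2p$.

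The function $(2\cosh z)^m-2\cosh mz$ is bounded, together with its first derivatives in $z$ and $m$. Let $q\ge q_0$, and suppose that $v=\xi'(q_1)-\xi'(q)$ is large. The Hopf–Cole formula gives

$$\Phi(q,z)=\frac1m\ln2\cosh mz+\frac{mv}2+\frac{\xi'(1)-\xi'(q_1)}2+O(e^{-cv}),$$

and this may be differentiated once in $z$ or in $m$. It follows that

$$\Gamma(q_0)=\tanh^2mh+o(1),\qquad G(q_1)=2\partial_m\mathcal P(x)=\beta^2-\frac{2\mathcal S(mh)}{m^2}+o(1).$$

It also follows that $\Gamma(q)\le1-c$ when $\xi'(q)\le1$.

When $\xi'(q)\le V/2$, the law of $h_q$ given $h_{q_0}$ is a Gaussian law tilted by a function comparable to $\cosh mz$. There we have $1-\Phi'^2\le1/\cosh mz+O(e^{-cp})$. Since $\Gamma$ is increasing, we conclude that

$$1-\Gamma(q)\le Ce^{-c\xi'(q)}\qquad(q_0\le q\le1).\tag{26}$$

The three functions $\Gamma(q_0)-q_0$, $\Gamma(q_1)-q_1$ and $G(q_1)$ therefore have opposite signs on the corresponding opposite faces of the box. By the Poincaré–Miranda theorem they have a common zero, which is interior.

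To check the strict inequalities we use $\Gamma'\le\xi''(1-\Gamma)$, and let $q$ increase from $q_0$.

* While $\xi''\le1/2$, we have $\Gamma'\le1/2$. So $\Gamma(q)<q$ for $q>q_0$, and $G$ decreases.
* Beyond this range, $1-q\le C\ln p/p$. Hence $\Gamma(q)<q$ persists until $\xi'(q)=1$, where $G\le-c$. From there until $\xi'(q)=K\ln p$, the function $G$ increases by at most $CK(\ln p)^2/p$, so it stays negative.
* For $\xi'(q)\ge K\ln p$ with $K$ large, (26) gives $\Gamma'<1$. So $\Gamma(q)-q$ is strictly decreasing, and on this range $G$ has its only maximum, equal to $0$, at $q_1$.

This proves (2). The limit of $m$ follows from $G(q_1)=0$. ∎

## 7. Conclusions

We have proved that the correction $-\frac1{2m}\ln N$ of [3] holds for Ising spins in a field, in the whole strictly stable one-step phase of even models. Its coefficient depends only on $m$. The overlaps $q_0,q_1$ enter both the probability of a mismatch and its cost, and they cancel in (25).

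In [3] the factor $1/2$ comes from a Gaussian integral over the block size. Here it comes from the upper limit $\sqrt N$ of the integral of $1/(ms)$, beyond which the typical fluctuations of $\ell$ no longer reach the ends of its range.

We have not identified the bounded term in (1), so the proposal of [3] for that constant is not tested. The proof also leaves out zero field, odd interactions and the marginal boundary of the one-step phase. For several steps of symmetry breaking, the argument suggests a coefficient $\frac12\sum_r1/m_r$, but this remains a conjecture.
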